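\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Ax}{\operatorname{Ax}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Beyond the second closed geodesic]{Beyond the second closed geodesic on manifolds with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rademacher and Taimanov gave conditions under which a closed manifold with infinite fundamental group has two closed geodesics. We weaken these conditions, and in many cases we replace ``two'' by ``infinitely many''.

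Suppose that $\pi_1(M)$ has infinitely many conjugacy classes. If $M$ is not aspherical, or if $\pi_1(M)$ has an unbounded quasimorphism, then an open and dense set of Riemannian or Finsler metrics has infinitely many non-contractible closed geodesics. This holds in every conformal class and in every $C^r$ topology, $0\le r\le\infty$. It follows that a $C^\infty$-generic Riemannian metric on \emph{any} closed non-aspherical manifold has infinitely many closed geodesics. Under further conditions on the higher homotopy groups we obtain infinitely many closed geodesics for \emph{every} Finsler metric.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, $X$ is its universal cover, and $G\cong\pi_1(M)$ is the deck group. Finsler metrics are smooth and strongly convex, and need not be reversible. Two closed geodesics are \emph{distinct} if they are not iterates of the same closed geodesic. For reversible metrics a geodesic is also identified with its reverse. We call a Finsler metric \emph{exceptional} if it has only finitely many distinct non-contractible closed geodesics.

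\subsection{Known results}

\emph{Two closed geodesics.}
Rademacher and Taimanov \cite[Theorem~1]{RT} proved that every reversible Finsler metric has two distinct non-contractible closed geodesics if $G$ is infinite and torsion-free and $H_1(M;\Z)$ is not a finite cyclic group. For non-reversible metrics they proved the same if $b_1(M)>0$, or if $G\neq1$ and all closed geodesics are hyperbolic \cite[Theorem~2]{RT}. For bumpy metrics see also \cite{Wa}.

\smallskip
\emph{Infinitely many, for every metric.}
This is known if $b_1(M)\ge2$, if $G\cong\Z$ \cite{BH}, if $G$ is infinite and solvable \cite{Ta93}, and for many connected sums \cite{RT2}. Now assume that $G$ has infinitely many conjugacy classes. It is an open problem whether every infinite finitely presented group has this property. Shelukhin and Zhang \cite{SZ} obtain infinitely many closed geodesics for every \emph{bumpy} metric if some $\pi_k(M)$, $k\ge2$, has non-zero $G$-invariants or coinvariants. For \emph{every} metric they need a homological hypothesis, such as an invariant class with non-zero Hurewicz image. The recent preprints \cite{OA,CDZ} treat Riemannian spheres, $3$-manifolds and simply connected compact rank one symmetric spaces. We do not use them.

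\smallskip
\emph{Infinitely many, for generic metrics.}
A $C^\infty$-generic Riemannian metric has infinitely many closed geodesics in each of the following cases:
\begin{itemize}
\item $G=1$ (Rademacher \cite{Ra94});
\item some $g\neq1$ has conjugate powers $g^k$ and $g^l$ with $0<k<l$ (Ballmann, Thorbergsson and Ziller \cite[Theorem~A]{BTZ});
\item some $\pi_k(M)$, $k\ge 2$, has non-zero invariants or coinvariants \cite{SZ};
\item $b_1(M)>0$ (Contreras and Mazzucchelli \cite{CM}, who obtain a $C^r$-open and dense set for $2\le r\le\infty$).
\end{itemize}
In \cite{SZ} the extension to all non-aspherical manifolds is raised as a problem. The obstacle named there is that $\Z[G]$ need not be Noetherian.

\subsection{New results}

A \emph{homogeneous quasimorphism} is a map $q\colon G\to\R$ such that $q(gh)-q(g)-q(h)$ is bounded and $q(g^m)=mq(g)$ for all $m\in\Z$. It is constant on conjugacy classes. A non-zero one exists whenever $G$ has an unbounded quasimorphism, for instance if $b_1(M)>0$.

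\begin{theorem}\label{thm:main}
Assume one of the following.
\begin{enumerate}
\item[(N)] $G$ has infinitely many conjugacy classes and $M$ is not aspherical.
\item[(Q)] $G$ has a non-zero homogeneous quasimorphism.
\end{enumerate}
Then every exceptional metric $F$ has a closed geodesic $c$ with the following property. For every smooth $\psi\colon M\to[0,\infty)$ with zero set $c(S^1)$ there is $\eta>0$ such that no Finsler metric $F'$ with
\[
e^{\psi-\eta}F\le F'\le e^{\psi+\eta}F
\]
is exceptional.

Consequently, for each $0\le r\le\infty$, a $C^r$-open and dense set of metrics has infinitely many distinct non-contractible closed geodesics. This holds among Finsler metrics, among reversible Finsler metrics, among Riemannian metrics, and within each conformal class.
\end{theorem}

Case (Q) extends the multiplicity result of \cite{CM} in the hypothesis, the class of metrics and the topology. Case (N) solves the problem from \cite{SZ}:

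\begin{corollary}\label{cor:generic}
A $C^\infty$-generic Riemannian metric on any closed non-aspherical manifold has infinitely many distinct closed geodesics. The same holds for aspherical $M$, except possibly when $G$ has all three of the following properties:
\begin{itemize}
\item it is covered by the conjugates of finitely many cyclic subgroups;
\item every $g\ne1$ has infinite cyclic centralizer;
\item every homogeneous quasimorphism vanishes.
\end{itemize}
\end{corollary}

The next three theorems need no genericity or non-degeneracy assumption. An element $g\in G$ is \emph{undistorted} if the word length of $g^m$ grows linearly in $m$.

\begin{theorem}\label{thm:every}
Suppose that $G$ has infinitely many conjugacy classes. If $M$ has an exceptional metric, then $G$ has undistorted elements. For each undistorted $g$, the centralizer of $g$ is infinite cyclic and $1-g$ is bijective on $\pi_k(M)$ for all $k\ge2$.

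As a consequence, every Finsler metric on $M$ has infinitely many distinct non-contractible closed geodesics if one of the following holds for some $k\ge2$.
\begin{enumerate}
\item[(a)] Some non-zero element of $\pi_k(M)$ has a finite $G$-orbit.
\item[(b)] The $G$-module $\pi_k(M)$ has a non-zero quotient on which $G$ acts through a finite group.
\item[(c)] $X$ is $(k-1)$-connected, $n\le 2k$, and $\pi_k(M)$ is not a divisible group.
\end{enumerate}
\end{theorem}

Parts (a) and (b) remove the bumpiness assumption from the theorem of \cite{SZ}. Part (b) applies, for example, if the Hurewicz map $\pi_k(M)\to H_k(M)$ is non-zero, or if $\pi_k(M)$ is a non-zero finitely generated abelian group. Part (c) applies when $n=4$ and $\pi_2(M)$ is not divisible.

\begin{theorem}\label{thm:two}
Let $G$ be infinite.
\begin{enumerate}
\item[(a)] Suppose that a reversible Finsler metric has only one non-contractible closed geodesic. Then $H_1(M;\Z)$ is finite cyclic, and every finite quotient of $G$ is cyclic. If in addition $G$ has infinitely many conjugacy classes, then $G$ is torsion-free, conditions (a)--(c) of Theorem~\ref{thm:every} all fail, and there is a second, contractible, closed geodesic unless $M$ is aspherical.
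\item[(b)] If $G$ has infinitely many conjugacy classes, then every non-reversible Finsler metric has two distinct non-contractible closed geodesics.
\end{enumerate}
\end{theorem}

Part (a) contains \cite[Theorem~1]{RT}, and part (b) contains \cite[Theorem~2(a)]{RT}. The last result holds for an arbitrary infinite fundamental group.

\begin{theorem}\label{thm:sum}
Let $G$ be infinite. Suppose that, for some $j\ge2$ and some coefficient field, a class in $H^j_c(X)$ is non-zero on some map $S^j\to X$. Then every Finsler metric on $M$ has infinitely many distinct contractible closed geodesics. This applies to $M_1\#M_2$ whenever $\pi_1(M_1)$ is infinite and $M_2$ is simply connected and not a homotopy sphere.
\end{theorem}

Connected sums of this type were treated in \cite{RT2} under the assumption $b_1(M_1)>0$.

\smallskip
We do not prove that every metric on every manifold with infinite fundamental group has a second closed geodesic. Two cases remain: infinite finitely presented groups with finitely many conjugacy classes, and the hypothetical aspherical manifolds described in \cite[Remark~1]{RT}. We know of no example of either kind.

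\subsection{Method and credit}
Section~\ref{sec:axes} adapts the method of Bangert and Hingston \cite{BH}, with stable length in place of degree. It uses Bangert's homotopy for iterated loops \cite{Ba,BK}. The perturbation $e^\psi F$ is taken from \cite{CM}, where it is combined with a calibrating closed $1$-form.

In case (N) there may be no such form, and a loop can run at no extra cost along any of the infinitely many lifts of $c$. The main new ingredient is Proposition~\ref{prop:trap}. It shows that a deformation through almost minimal paths can nevertheless move a path only a bounded distance. This confines the relevant homotopies to a tube around one lift of $c$. The homology of that tube is finitely generated over the Noetherian ring $\Z[t^{\pm1}]$, so $\Z[G]$ plays no role.

\section{Axes of an exceptional metric}\label{sec:axes}

Let $L_F$ and $d_F$ be the length and the (possibly asymmetric) distance on $X$. The \emph{stable length} of $g\in G$ is
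\[
\tau_F(g)=\lim_{m\to\infty} d_F(x,g^mx)/m .
\]
It does not depend on $x$ and is invariant under conjugation. It satisfies $\tau_F(g)\le d_F(x,gx)$, and $\tau_F(g^m)=m\tau_F(g)$ for $m\ge0$. It is positive exactly when $g$ is undistorted. So a group with an undistorted element has infinitely many conjugacy classes.

Let $P_g$ be the space of continuous paths $\gamma\colon\R\to X$ with $\gamma(t+1)=g\gamma(t)$, with the uniform topology. For $\gamma\in P_g$, the number $L_F(\gamma)$ means the length of one period. The space $P_g$ is path connected, and it covers the component of the free loop space of $M$ determined by $g$.

The map $\ev\colon P_g\to X$, $\gamma\mapsto\gamma(0)$, is a fibration. For $k\ge2$ we identify $\pi_{k-1}$ of its fibre with $\pi_k(X)=\pi_k(M)$, by sending a family of paths to the sphere that it sweeps out. The connecting homomorphism is then
\begin{equation}\label{eq:conn}
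\pm(1-g)\colon\pi_k(X)\to\pi_k(X);
\end{equation}
see \cite{Ta85} or \cite[Section~2.2]{RT}.

An \emph{axis} of an undistorted element $g$ is a path $\gamma\in P_g$ of constant speed with $L_F(\gamma)=\tau_F(g)$. An axis is a globally minimizing geodesic. Let $\Ax(g)\subset P_g$ be the set of axes.

In the rest of this section $F$ is exceptional, and we drop it from the notation. Let $c_1,\dots,c_N$ be its prime non-contractible closed geodesics, with both orientations listed if $F$ is reversible. Let $a_i\in G$ represent $c_i$.

\begin{lemma}\label{lem:classes}
Every $g\ne1$ is conjugate to a positive power of some $a_i$. The elements with $\tau(g)=0$ form finitely many conjugacy classes.
\end{lemma}

\begin{proof}
Each non-trivial free homotopy class contains a shortest loop, which is some $c_i^k$. This proves the first claim. If infinitely many classes had $\tau=0$, then for some $i$ with $\tau(a_i)=0$ infinitely many iterates $c_i^k$ would be shortest in their classes. This gives $\tau(a_i)=L(c_i)>0$, a contradiction.
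\end{proof}

\begin{lemma}\label{lem:deform}
There is $\varepsilon>0$ such that the following holds for every undistorted $g$.
\begin{enumerate}
\item[(a)] The path components of $\Ax(g)$ are the sets $\{\gamma(\cdot+u):u\in\R\}\cong\R$.
\item[(b)] Let $f\colon Z\to P_g$ be continuous, with $Z$ compact and $\sup L\circ f<(1+\varepsilon)\tau(g)$. Then $f$ is homotopic, relative to $f^{-1}(\Ax(g))$, to a map into $\Ax(g)$, through paths of length at most $1+\sup L\circ f$.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed geodesic in the class of $g$ is some $c_i^k$, with $\tau(g)=k\tau(a_i)>0$. Its length is $\tau(g)\,L(c_i)/\tau(a_i)$. Choose $\varepsilon$ so that none of the finitely many ratios $L(c_i)/\tau(a_i)$ lies in $(1,1+\varepsilon)$. Then no closed geodesic in the class of $g$ has length in $(\tau(g),(1+\varepsilon)\tau(g))$. Those of length $\tau(g)$ form finitely many circles in the loop space, and $\Ax(g)$ is the preimage of these circles. Since axes are injective, (a) follows.

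For (b), first replace the paths by inscribed broken geodesics, and then parametrize them with constant speed. These standard homotopies fix the axes and do not increase length. We now have a compact family of $H^1$ loops whose energy $\int_0^1F(\dot\gamma)^2dt$ is at most $(\sup L\circ f)^2$.

The energy is $C^1$ with locally Lipschitz differential and satisfies the Palais--Smale condition \cite{Me}. Below the level $(1+\varepsilon)^2\tau(g)^2$ its only critical value on this component is the minimum. So the negative gradient flow pushes the family into an arbitrarily small tubular neighbourhood of the minimal circles, which we retract onto them. Finally, lift the homotopy to $P_g$.
\end{proof}

Let $I=[0,1]$. For a family $f$ in $P_g$, let $f^{(m)}$ be the family in $P_{g^m}$ obtained by replacing each $\gamma(t)$ by $\gamma(mt)$.

\begin{lemma}\label{lem:bangert}
Let $g$ be undistorted, let $k\ge1$, and let $f\colon I\times I^{k-1}\to P_g$ be a Lipschitz family of paths. Assume that $f(0,y)$ and $f(1,y)$ are axes for all $y$, and that $f(s,y)$ does not depend on $s$ for $y\in\partial I^{k-1}$. Then for large $m$ the family $f^{(m)}$ is homotopic, relative to $\partial I^k$, to a map into $\Ax(g^m)$.
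\end{lemma}

\begin{proof}
Let $\chi_s(t)$ be the point of $[0,1]$ nearest to $s(1+m/2)-\operatorname{dist}(t,m\Z)$. The function $\chi_s$ is $m$-periodic and $1$-Lipschitz, with $\chi_0=0$ and $\chi_1=1$. In each period it lies in $(0,1)$ for time at most $2$.

Consider the paths $t\mapsto f(\chi_s(t),y)(t)$. Where $\chi_s\in\{0,1\}$ they run along axes. So their length on $[0,m]$ is at most $m\tau(g)+C$, with $C$ independent of $m$. After rescaling time they form a family in $P_{g^m}$. Linear interpolation between $\chi_s$ and the constant function $s$ gives a homotopy from this family to $f^{(m)}$, relative to $\partial I^k$. Lemma~\ref{lem:deform} applies as soon as $C<\varepsilon m\tau(g)$.
\end{proof}

\begin{proposition}\label{prop:axes}
Let $g$ be undistorted.
\begin{enumerate}
\item[(a)] The centralizer of $g$ is an infinite cyclic group $\langle a\rangle$, where $g$ is a positive power of $a$. Every $a^k$ with $k\ge1$ has centralizer $\langle a\rangle$ and has exactly one axis, up to shift. All these axes parametrize the same oriented line $A$.
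\item[(b)] The group $G_a=\{h\in G: h\langle a\rangle h^{-1}\cap\langle a\rangle\ne1\}$ contains $\langle a\rangle$ with index at most $2$. Every element of $G_a\setminus\langle a\rangle$ has order $2$.
\item[(c)] The map $1-g$ is bijective on $\pi_k(X)$ for every $k\ge2$.
\end{enumerate}
\end{proposition}

We call $a$ the \emph{root} of $g$.

\begin{proof}
(a) Any two axes of an undistorted element can be joined by a Lipschitz family. By Lemma~\ref{lem:bangert} with $k=1$ and Lemma~\ref{lem:deform}(a), they differ by a shift.

For large $m$ we have $d_F(x,g^mx)<(1+\varepsilon)\tau(g^m)$, so $g^m$ has an axis $\gamma$ by Lemma~\ref{lem:deform}(b). The elements of $G$ that map $\gamma$ to a shift of $\gamma$ act freely and properly on $\R$ by translations. So they form an infinite cyclic group $\langle a\rangle$, where $a$ shifts forward. Since $\gamma$ is minimizing, a rescaling of $\gamma$ is the axis of $a^k$ for each $k\ge1$. If $h$ commutes with $a^k$, it maps this axis to an axis of $a^k$, so $h\in\langle a\rangle$. In particular $g\in\langle a\rangle$, and $g$ shifts forward because $g^m$ does.

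(b) For $h\in G_a$ write $ha^ih^{-1}=a^k$ with $i>0$. The sign of $k$ defines a homomorphism $G_a\to\{\pm1\}$. If $k>0$, then $hA$ is the axis of $a^k$, so $h\in\langle a\rangle$. If $k<0$, then $h\notin\langle a\rangle$, but $h$ commutes with $h^2\in\langle a\rangle$. By (a), $h^2=1$.

(c) Let $\gamma$ be the axis of $g$ and let $v\in\pi_k(X)$. Suppose that $gv=v$. By \eqref{eq:conn}, $v=[\ev\circ f]$ for some $f\colon(I^k,\partial I^k)\to(P_g,\gamma)$, which we may take to be Lipschitz. For large $m$, Lemmas~\ref{lem:bangert} and~\ref{lem:deform}(a) show that $f^{(m)}$ is null-homotopic. Since $\ev\circ f^{(m)}=\ev\circ f$, we get $v=0$.

Now let $v$ be arbitrary. Represent it by a family $\beta$ of paths from $\gamma(0)$ to $\gamma(1)$, parametrized by $I^{k-1}$ and equal to $\gamma|_{[0,1]}$ on $\partial I^{k-1}$. We may assume that the lengths are at most $\tau(g)+C-1$ for some constant $C$. Appending $\gamma|_{[1,m]}$ gives a family $\beta_m$ in the fibre of $P_{g^m}$, which again represents $v$. By Lemma~\ref{lem:deform}, for all large $m$,
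\begin{equation}\label{eq:bump}
\text{$\beta_m$ is null-homotopic in }\{\gamma'\in P_{g^m}:L(\gamma')\le m\tau(g)+C\}.
\end{equation}
By \eqref{eq:conn}, $v\in(1-g^m)\pi_k(X)\subset(1-g)\pi_k(X)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:every} and \ref{thm:two}}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
Suppose that an exceptional metric exists. The first paragraph of the theorem follows from Lemma~\ref{lem:classes} and Proposition~\ref{prop:axes}. Fix an undistorted $g$. Then $1-g^m$ is bijective on all higher homotopy groups, for all $m\ge1$. In case (a) some $1-g^m$ is not injective, and in case (b) some $1-g^m$ is not surjective. So both cases are contradictory.

In case (c) put $V=\pi_k(X)=H_k(X)$, and choose a prime $p$ with $V/pV\ne0$. Let $t$ act as $g$. Every non-zero element of $\mathbb F_p[t^{\pm1}]$ divides some $1-t^m$, so $V/pV$ is a vector space over $\K=\mathbb F_p(t)$. Hence there is an additive surjection $\alpha\colon V\to\K$ with $\alpha(gv)=t\alpha(v)$. Let $\bar\alpha$ be its composition with the field automorphism $t\mapsto t^{-1}$.

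It also follows that $V$ is not finitely generated over $\Z[t^{\pm1}]$. So the manifold $X/\langle g\rangle$ is not compact. It therefore has the homotopy type of a complex of dimension at most $n-1\le2k-1$.

Let $Y$ and $\bar Y$ be Eilenberg--MacLane spaces $K(\K,k)$ with based actions of $\langle g\rangle$ that induce multiplication by $t$ and by $t^{-1}$ respectively. A map $\phi\colon X\to Y\times\bar Y$ inducing $(\alpha,\bar\alpha)$ is homotopic to $g\phi g^{-1}$. Such a homotopy extends to an equivariant map $X\times\R\to Y\times\bar Y$, where $g$ acts on $\R$ by unit translation. Restricting it to the graph of an equivariant function $X\to\R$, we may assume that $\phi$ is equivariant. The pair $(Y\times\bar Y,Y\vee\bar Y)$ is $(2k-1)$-connected, so we may deform $\phi$ equivariantly into $Y\vee\bar Y$.

The Whitehead product identifies $\pi_{2k-1}(Y\vee\bar Y)$ with $\K\otimes_\Z\K$, on which $g$ acts by $t\otimes t^{-1}$. Composing $\phi_*$ with multiplication gives a $g$-invariant homomorphism $\pi_{2k-1}(X)\to\K$. It sends $[v,w]$ to $\alpha(v)\bar\alpha(w)\pm\alpha(w)\bar\alpha(v)$. For $\alpha(v)=1$ and $\alpha(w)=t$ this is $t^{-1}\pm t\ne0$. So $1-g$ is not surjective on $\pi_{2k-1}(X)$, a contradiction.
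\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
(a) Here $G$ is the union of the conjugates of $\langle a_1\rangle$. A finite group is not the union of the conjugates of a proper subgroup, so every finite quotient of $G$ is cyclic. Also $H_1(M;\Z)$ is generated by $a_1$. If it were infinite, the map $G\to H_1(M;\Z)$ would have trivial kernel. Then $G\cong\Z$, so $M$ is not aspherical. The first non-zero higher homotopy group is a homology group of $X$, hence a finitely generated $\Z[t^{\pm1}]$-module. It has a non-zero finite quotient, which contradicts Theorem~\ref{thm:every}(b).

If $G$ has infinitely many conjugacy classes, then $a_1$ is undistorted by Lemma~\ref{lem:classes}. So $G$ is torsion-free, and Theorem~\ref{thm:every} excludes its conditions (a)--(c). If $M$ is not aspherical, the Lyusternik--Fet theorem gives a contractible closed geodesic. It is distinct from $c_1$ because $a_1$ has infinite order.

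(b) Otherwise every $g\ne1$ is conjugate to a positive power of $a_1$. Again $a_1$ is undistorted and $G$ is torsion-free. Let $a$ be the root of $a_1$. Then $a^{-1}=ha^kh^{-1}$ for some $k>0$, so $h\in G_a\setminus\langle a\rangle$. By Proposition~\ref{prop:axes}(b), $h$ has order $2$, a contradiction.
\end{proof}

\section{Almost minimal paths are trapped}\label{sec:trap}

\subsection{Setting}
Let $F_0$ be an exceptional metric, $a$ the root of an undistorted element, $A$ its axis, and $c$ the closed geodesic covered by $A$. Let $\psi\ge0$ be smooth with zero set $c(S^1)$, and put $F_1=e^\psi F_0$. We write $L_i,d_i,\tau_i$ for the quantities associated with $F_i$.

Fix a Riemannian metric $|\cdot|$ on $M$ and a constant $\kappa$ such that
\[
|\cdot|\le e^{-1}F_0,\qquad eF_1\le\kappa|\cdot| .
\]
From now on, length, speed and distance without further qualification refer to $|\cdot|$. So do the distance function $d$, the closed balls $B(x,r)$ and the closed neighbourhoods $N_r(\cdot)$.

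The \emph{defect} of a rectifiable path $\sigma$ from $x$ to $y$ in $X$ is
\[
\df\sigma=L_1(\sigma)-d_0(x,y)\ge0 .
\]
It is superadditive under concatenation. In particular it does not increase when we pass to a subpath. A non-constant path of defect zero traces a minimizing $F_0$-geodesic contained in $GA=\bigcup_h hA$.

\begin{lemma}\label{lem:single}
An $F_0$-geodesic $\sigma$ contained in $GA$ is contained in a single translate $hA$.
\end{lemma}

\begin{proof}
Let $\Sigma^+$ be the set of tangent directions of the oriented lines $hA$, and let $\Sigma^-$ be the set of opposite directions. Each of these sets is a locally finite disjoint union of closed subsets, one for each oriented line. The sets $\sigma^{-1}(hA)$ form a locally finite closed cover of an interval, so the union of their interiors is dense. Hence the direction of $\sigma$ always lies in $\Sigma^+\cup\Sigma^-$. If it ever lies in $\Sigma^+$, then $\sigma$ is part of some $hA$ by uniqueness of geodesics. Otherwise it stays in $\Sigma^-$, and by connectedness in the part belonging to one line.
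\end{proof}

A \emph{periodic line} is a properly embedded line $\ell\subset X$ together with an infinite cyclic group $S_\ell\subset G$ acting cocompactly on it. For $hA$ we take the group $h\langle a\rangle h^{-1}$, and similarly for other axes.

\begin{lemma}\label{lem:overlap}
Consider finitely many $G$-orbits of periodic lines. For every $r$ there is $\rho(r)$ such that any two of these lines with $S_\ell\cap S_{\ell'}=1$ satisfy
\[
\diam\bigl(N_r(\ell)\cap N_r(\ell')\bigr)\le\rho(r).
\]
\end{lemma}

\begin{proof}
The family is locally finite. So, up to the action of $G$, only finitely many pairs have a non-empty intersection of this kind. Suppose that one such intersection is unbounded, and let $s,s'$ generate $S_\ell,S_{\ell'}$. Then there are infinitely many integers $i$, and integers $k_i$, for which $d(s^ix,s'^{k_i}x)$ stays bounded. Since the action is proper, two of the elements $s^{-i}s'^{k_i}$ coincide. Hence $S_\ell\cap S_{\ell'}\ne1$.
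\end{proof}

Let $\cL$ consist of the lines $hA$, where $h$ runs through a set of representatives of $G/G_a$ that contains $1$. In the rest of this section, ``line'' means a member of $\cL$. Lemma~\ref{lem:overlap} applies to any two different lines. By Proposition~\ref{prop:axes}(b) and cocompactness, we can fix $r_0$ such that every translate $hA$, and every point of $X$, lies in $N_{r_0-1}(\ell)$ for some line $\ell$.

Fix $K\ge1$. A \emph{$K$-quasigeodesic} is a unit speed path $\gamma\colon\R\to X$ such that
\[
|t-t'|\le K\bigl(d(\gamma(t),\gamma(t'))+1\bigr)\quad\text{for all }t,t'.
\]
Put $\omega(r)=K(\rho(r)+1)$. For different lines $\ell,\ell'$,
\begin{equation}\label{eq:time}
\text{a $K$-quasigeodesic spends time at most $\omega(r)$ in $N_r(\ell)\cap N_r(\ell')$.}
\end{equation}
A path is \emph{$(C,T)$-tight} if all its subpaths of length at most $T$ have defect at most $C$. By a \emph{family} we now mean $K$-quasigeodesics $\gamma_s$, with $s$ in a compact interval $J$, whose images $\Gamma_s$ vary continuously in the Hausdorff distance.

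\begin{proposition}[Trapping]\label{prop:trap}
For all $K$ and $C$ there are $\Theta$ and $T$ with the following property. If all members of a family are $(C,T)$-tight, then any two of the sets $\Gamma_s$ are at Hausdorff distance at most $\Theta$.
\end{proposition}

The idea is that a tight path looks like a polygon with boundedly many sides, each running along a line. Different lines diverge, so a corner between two long sides cannot move far.

\subsection{Two lemmas}

\begin{lemma}\label{lem:cover}
There is an integer $b=b(K,C)$ such that every subpath of a $K$-quasigeodesic with defect at most $C$ is covered by the $r_0$-neighbourhoods of at most $b$ lines.
\end{lemma}

\begin{proof}
Fix an integer $\lambda>\omega(r_0)$. Call a path of length $2\lambda$ \emph{good} if it lies in the $r_0$-neighbourhood of one line. There is $\delta>0$ such that every path of length $2\lambda$ and defect less than $\delta$ is good. Otherwise we could take bad paths with defects tending to $0$, translate them into a compact set, and pass to a uniform limit. Length is lower semicontinuous, so the limit has defect $0$. By Lemma~\ref{lem:single} it lies in some $N_{r_0-1}(\ell)$, a contradiction.

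Let the given subpath start at time $0$, and consider its pieces over the intervals $[i\lambda,(i+2)\lambda]$. Superadditivity, applied to even and odd $i$ separately, shows that at most $2C/\delta$ pieces are bad. By \eqref{eq:time}, consecutive good pieces lie near the same line. So $1+2C/\delta$ lines suffice for the good pieces. Any path of length at most $1$ lies in some $N_{r_0}(\ell)$. So $2\lambda$ lines suffice for each bad piece, and also for the remainder at the end.
\end{proof}

\begin{lemma}\label{lem:pin}
For every $r$ there are $r'$ and $r''$ with the following property. Let $(\gamma_s)_{s\in J}$ be a family, let $y\in\Gamma_{s_0}$, and let $\ell$ be a line with $\Gamma_s\cap B(y,r'')\subset N_r(\ell)$ for all $s$. Then $d(y,\Gamma_s)\le r'$ for all $s$.
\end{lemma}

\begin{proof}
Parametrize $\ell$ by $F_0$-arclength. For $p\in N_r(\ell)$ choose $u(p)\in\R$ with $d(p,\ell(u(p)))\le r$. Since $\ell$ is $F_0$-minimizing,
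\[
d(p,p')-2r\le|u(p)-u(p')|\le\kappa\bigl(d(p,p')+2r\bigr).
\]
Put $\xi=\kappa(1+2r)$, $r'=\xi+2r$ and $r''=W+r'+1$, where $W$ is a large integer depending only on $K,\kappa,r$.

Suppose that $d(y,\Gamma_s)\le r'+1$. After a shift of the parameter, $d(y,\gamma_s(0))\le r'+1$. The numbers $u_i=u(\gamma_s(i))$ are then defined for integers $|i|\le W$. Consecutive ones differ by at most $\xi$, and
\[
|u_{\pm W}-u_0|\ge W':=W/K-1-2r .
\]

If $u_W$ and $u_{-W}$ were on the same side of $u_0$, there would be $i,i'\ge0$ such that $u_i$ and $u_{-i'}$ are both within $\xi$ of the same number $u_0\pm W'$. Then $i\ge W'/\xi-1$, while the quasigeodesic inequality gives $i+i'\le K(2\xi+2r+1)$. This is impossible for large $W$, so they are on opposite sides.

Since $|u(y)-u_0|\le\kappa(r'+1+2r)$, for large $W$ the number $u(y)$ lies between $u_{-W}$ and $u_W$. So it is within $\xi$ of some $u_i$, and $d(y,\Gamma_s)\le r'$. Thus the continuous function $s\mapsto d(y,\Gamma_s)$ takes no value in $(r',r'+1]$. It vanishes at $s_0$, which proves the lemma.
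\end{proof}

\subsection{Proof of Proposition~\ref{prop:trap}}
Let $b=b(K,C)$. We prove the following statement by downward induction on $k=b+1,b,\dots,0$.

\begin{quote}
$(*_k)$ There are constants $\Theta_k$ and $R_k$ with the following property. Let $(\gamma_s)_{s\in J}$ be a family and let $x\in\Gamma_{s_0}$. For each $s$ let $\cA_s$ be a set of at most $b$ lines whose $r_0$-neighbourhoods cover $\Gamma_s\cap B(x,R_k)$. Suppose that a set $\cS$ of $k$ lines is contained in every $\cA_s$. Then $d(x,\Gamma_s)\le\Theta_k$ for all $s\in J$.
\end{quote}

Statement $(*_0)$ implies the proposition, with $\Theta=\Theta_0$ and $T=K(2R_0+1)$. Indeed, $\Gamma_s\cap B(x,R_0)$ lies on a subpath of length at most $T$, so Lemma~\ref{lem:cover} provides the sets $\cA_s$.

Statement $(*_{b+1})$ is vacuous, and we take $\Theta_{b+1}=R_{b+1}=0$. Assume $(*_{k+1})$ and put
\[
\theta=\Theta_{k+1}+1,\qquad \mu=b\,\omega(r_0+\theta),\qquad r_1=r_0+b\mu+1 .
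\]
Let $r',r''$ be given by Lemma~\ref{lem:pin} for $r=r_1$, and put
\begin{gather*}
R'=b^2\omega(r_1+r'')+1,\qquad R=R'+r''+b\mu+1,\\
R_k=R+\theta+R_{k+1},\qquad \Theta_k=\max(R+\theta,\;R'+r').
\end{gather*}
Consider data as in $(*_k)$.

\smallskip
\emph{Case 1: for some $s_1$ and some $\ell\in\cA_{s_1}\setminus\cS$, the path $\gamma_{s_1}$ spends time more than $\mu$ in $B(x,R)\cap N_{r_0}(\ell)$.}

Put $Z=\Gamma_{s_1}\cap B(x,R)\cap N_{r_0}(\ell)$ and $\varphi(s)=\sup_{y\in Z}d(y,\Gamma_s)$. The function $\varphi$ is continuous. Let $J'$ be the component of $\{\varphi\le\theta\}$ that contains $s_1$.

For $s\in J'$, the set $Z$ is covered by the $(r_0+\theta)$-neighbourhoods of the lines in $\cA_s$. If $\ell$ were not in $\cA_s$, then by \eqref{eq:time} the path $\gamma_{s_1}$ would spend time at most $b\,\omega(r_0+\theta)=\mu$ in $Z$. Hence $\cS\cup\{\ell\}\subset\cA_s$ for all $s\in J'$.

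So $(*_{k+1})$ applies on $J'$ to each $y\in Z$, and gives $\varphi\le\theta-1$ on $J'$. By continuity, $J'=J$. Therefore $d(x,\Gamma_s)\le R+\theta$ for all $s$.

\smallskip
\emph{Case 2: otherwise.}

Every $\gamma_s$ then spends time at most $b\mu$ in $B(x,R)\setminus\bigcup_{\ell\in\cS}N_{r_0}(\ell)$. Since it has unit speed,
\[
\Gamma_s\cap B(x,R'+r'')\subset\bigcup_{\ell\in\cS}N_{r_1}(\ell)\qquad\text{for all }s.
\]
By \eqref{eq:time}, the path $\gamma_{s_0}$ spends time less than $R'$ within distance $r_1+r''$ of two different lines of $\cS$. So some $y\in\Gamma_{s_0}\cap B(x,R')$ is within $r_1+r''$ of only one line $\ell\in\cS$. Then $\Gamma_s\cap B(y,r'')\subset N_{r_1}(\ell)$ for all $s$. Lemma~\ref{lem:pin} gives $d(x,\Gamma_s)\le R'+r'$ for all $s$. This completes the induction. \qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:generic}}

Let $F_0=F$ be exceptional, with $a_1,\dots,a_N$ as in Section~\ref{sec:axes}. If $q$ is a homogeneous quasimorphism, then $|q|$ is bounded by a multiple of the word length. So every $g$ with $q(g)\ne0$ is undistorted, and (Q) implies that $G$ has infinitely many conjugacy classes. In case (Q) we may therefore assume that $M$ is aspherical.

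\subsection{Common preparation}
In case (N), let $a$ be the root of any undistorted element. One exists by Lemma~\ref{lem:classes}.

In case (Q), some $a_i$ has $q(a_i)>0$ by the same lemma. Among these choose one that maximizes $q(a_i)/\tau_0(a_i)$, and let $a$ be its root. Normalize $q$ so that $q(a)=1$. By Lemma~\ref{lem:classes},
\begin{equation}\label{eq:cal0}
q(g)\,\tau_0(a)\le\tau_0(g)\qquad\text{for all }g\in G.
\end{equation}

In both cases let $A,c,\psi,F_1$ be as in Section~\ref{sec:trap}. Fix $o\in A$ and put $\tau=\tau_0(a)=\tau_1(a)$. Suppose that $F_2$ is an exceptional metric with
\[
e^{-\eta}F_1\le F_2\le e^\eta F_1,\qquad 0<\eta\le1 .
\]
We derive a contradiction when $\eta$ is small. Below, \emph{constants do not depend on $F_2$, $\eta$ or $m$}, whereas the meaning of ``large $m$'' may depend on $F_2$. Note that $|\cdot|\le F_i\le\kappa|\cdot|$ for $i=0,1,2$, and that $\tau_2(a)\le e^\eta\tau$.

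By Proposition~\ref{prop:axes}, $a$ has an $F_2$-axis $A_2$. Its points satisfy $d(x,ax)\le e\tau$. Write a point satisfying this inequality as $x=hx'$, with $x'$ in a fixed compact set. Then $h^{-1}ah$ lies in a fixed finite set. So $h$ lies in one of finitely many fixed right cosets of the centralizer $\langle a\rangle$. Hence there is a constant $r_*$ with
\[
A_2\subset N_{r_*}(A).
\]
Choose $o_2\in A_2$ with $d(o,o_2)\le r_*+\tau$.

\begin{lemma}\label{lem:est}
Let $C,C'\ge0$.
\begin{enumerate}
\item[(a)] Let $g$ be undistorted with $\tau_2(g)\ge2C$, and let $\gamma\in P_g$ satisfy $L_2(\gamma)\le\tau_2(g)+C$. Then $\gamma$, parametrized with unit speed, is a $K$-quasigeodesic for $K=2(\kappa+C)$.
\item[(b)] Let $\sigma$ be a path from $x$ to $y$ of length at most $T$. Suppose that, for some $p\in\R$,
\[
L_2(\sigma)\le p\,\tau_2(a)+C'\qquad\text{and}\qquad p\,\tau\le d_0(x,y)+C' .
\]
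Then $\df\sigma\le2C'+2\eta\kappa T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\sigma$ be a subpath from $x$ to $y$. Extend it to $k$ full periods, with $k\ge1$ minimal. Then
\[
k\tau_2(g)\le d_2(x,g^kx)\le d_2(x,y)+kL_2(\gamma)-L_2(\sigma).
\]
Also $2C(k-1)\le L_2(\sigma)$. Hence
\[
L_2(\sigma)\le d_2(x,y)+kC\le\kappa\, d(x,y)+C+L_2(\sigma)/2 .
\]

(b) We may replace $p$ by $\max(p,0)$. Then
\[
e^{-2\eta}L_1(\sigma)\le e^{-\eta}L_2(\sigma)\le p\tau+C'\le d_0(x,y)+2C' .
\]
Finally, $(1-e^{-2\eta})L_1(\sigma)\le2\eta\kappa T$.
\end{proof}

\subsection{Case (N)}
Let $j\ge2$ be minimal with $\pi_j(X)\ne0$, and fix $v\ne0$ in $\pi_j(X)=H_j(X)$. Represent $v$ by a fixed Lipschitz family of loops at $o$. Move the base point to $o_2$ along a shortest path, and append the segment of $A_2$ from $o_2$ to $ao_2$. This gives a family $\beta$ as in the proof of Proposition~\ref{prop:axes}(c). Its $F_2$-lengths are at most $\tau_2(a)+C-1$ for a constant $C$.

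Let $Q_m$ be the path component of
\[
\{\gamma\in P_{a^m}:L_2(\gamma)\le m\tau_2(a)+C\}
\]
that contains the axis. By \eqref{eq:bump}, $\beta_m$ is null-homotopic in $Q_m$ for large $m$.

\begin{lemma}\label{lem:tube}
There are constants $D$ and $\eta_0>0$ such that, for $\eta\le\eta_0$ and large $m$, all paths in $Q_m$ lie in $N_D(A)$.
\end{lemma}

\begin{proof}
For large $m$, the paths in $Q_m$ are $K$-quasigeodesics with $K=2(\kappa+C)$.

Let $\sigma$ be a subpath of some $\gamma\in Q_m$, not longer than one period, whose end points $x,y$ lie in $N_r(A)$. Choose integers $i,p$ such that $x$ is within $r+\tau$ of $a^io$ and $y$ is within $r+\tau$ of $a^{i+p}o$. The rest of the period runs from $y$ to $a^mx$, so its $F_2$-length is at least $(m-p)\tau_2(a)-2\kappa(r+\tau)$. Also $p\tau\le d_0(x,y)+2\kappa(r+\tau)$. So Lemma~\ref{lem:est}(b) applies with $C'=C+2\kappa(r+\tau)$. It gives
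\begin{equation}\label{eq:Cr}
\df\sigma\le C(r):=2C+4\kappa(r+\tau)+1\qquad\text{if $\sigma$ has length at most }1/(2\eta\kappa).
\end{equation}

Let $\Theta,T$ be given by Proposition~\ref{prop:trap} for $K$ and $C(r_0)$. Put
\[
D=r_*+\Theta,\qquad b'=b(K,C(D+1)),\qquad T'=b'\omega(D+1+r_0)+1 .
\]
Choose $\eta_0$ with $2\eta_0\kappa(T+2T')\le1$. For large $m$, one period is longer than $T+2T'$.

We claim that every $\gamma\in Q_m$ lying in $N_{D+1}(A)$ is $(C(r_0),T)$-tight. By \eqref{eq:Cr} and Lemma~\ref{lem:cover}, each subpath of length $T'$ is covered by the $r_0$-neighbourhoods of at most $b'$ lines. By \eqref{eq:time}, the lines other than $A$ account for time less than $T'$. So each such subpath meets $N_{r_0}(A)$. Hence every subpath of length at most $T$ extends to a subpath of length at most $T+2T'$ with end points in $N_{r_0}(A)$. Applying \eqref{eq:Cr} with $r=r_0$ proves the claim.

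Now suppose that some path in $Q_m$ leaves $N_{D}(A)$. Join the axis $A_2$ to it within $Q_m$. If the maximal distance from $A$ reaches $D+1$ during this deformation, stop at the first such moment. We obtain a family of $(C(r_0),T)$-tight paths whose last member is not contained in $N_D(A)$. But by Proposition~\ref{prop:trap} that member lies in $N_\Theta(A_2)\subset N_D(A)$, a contradiction.
\end{proof}

Lift a triangulation of $M$ to $X$. Choose a connected $a$-invariant subcomplex $Y\supset N_D(A)$ with $Y/\langle a\rangle$ finite. Let $t$ act as $a$. Since $\Z[t^{\pm1}]$ is Noetherian, $H_j(Y)$ is a finitely generated $\Z[t^{\pm1}]$-module. So is its image $V_Y\subset H_j(X)$.

For large $m$, Lemma~\ref{lem:tube} shows that $\beta_m$ is null-homotopic in $\ev^{-1}(Y)\subset P_{a^m}$. The homotopy sequence of the fibration $\ev^{-1}(Y)\to Y$ and \eqref{eq:conn} show that $v=(1-a^m)w_m$, with $w_m$ in the image of $\pi_j(Y)$. Thus
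\[
v\in(1-t^m)V_Y\qquad\text{for all large }m.
\]

Let $\mathfrak m$ be a maximal ideal of $\Z[t^{\pm1}]$ that contains the annihilator of $v$. By Krull's intersection theorem, $v$ is non-zero in some quotient $V_Y/\mathfrak m^kV_Y$. This quotient is finite, because the field $\Z[t^{\pm1}]/\mathfrak m$ is finite. So $t^m$ acts trivially on it for arbitrarily large $m$. This contradicts the last display and settles case (N).

\subsection{Case (Q)}
We first show that, for small $\eta$,
\begin{equation}\label{eq:cal2}
q(g)\,\tau_2(a)\le\tau_2(g)\qquad\text{for all }g\in G.
\end{equation}
By Lemma~\ref{lem:classes} it suffices to check the finitely many $a_i$ with $q(a_i)>0$. If $a_i$ is conjugate to a power of $a$, equality holds.

Otherwise let $\nu_i$ be the least $F_1$-length in $P_{a_i}$. Clearly $\nu_i\ge\tau_0(a_i)$. If equality held, the $F_0$-axis of $a_i$ would lie in $GA$, hence in some $hA$ by Lemma~\ref{lem:single}. Lemma~\ref{lem:overlap} and Proposition~\ref{prop:axes}(a) would then give $a_i\in h\langle a\rangle h^{-1}$, which we have excluded. So $\nu_i>\tau_0(a_i)\ge q(a_i)\tau$. Since $a_i$ has an $F_2$-axis, for small $\eta$ we get
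\[
\tau_2(a_i)\ge e^{-\eta}\nu_i\ge e^\eta q(a_i)\tau\ge q(a_i)\tau_2(a).
\]
This proves \eqref{eq:cal2}.

Since $M$ is aspherical and $n\ge2$, we can fix $g\in G\setminus\langle a\rangle$. Put $g_m=a^mg$, so that $q(g_m)-m$ is bounded. Consider the path in $P_{g_m}$ whose period follows $A_2$ from $o_2$ to $a^mo_2$ and then a shortest path to $g_mo_2$. Its $F_2$-length is at most $q(g_m)\tau_2(a)+C-1$ for a constant $C$. For large $m$, by \eqref{eq:cal2} and Lemma~\ref{lem:deform}, it can be deformed to the $F_2$-axis $\ell_m$ of $g_m$ through paths $\gamma$ with
\[
L_2(\gamma)\le q(g_m)\tau_2(a)+C\le\tau_2(g_m)+C .
\]
By Lemma~\ref{lem:est}(a), these paths are $K$-quasigeodesics for a constant $K$.

We check that they are tight. Let $\sigma$ be a subpath of such a path $\gamma$, from $x$ to $y$ and not longer than one period. Choose $h,h'\in G$ with $d(x,ho)\le\diam M$ and $d(y,h'o)\le\diam M$, and put $p=q(h^{-1}h')$. By \eqref{eq:cal0},
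\[
p\tau\le d_0(ho,h'o)\le d_0(x,y)+2\kappa\diam M .
\]
The rest of the period runs from $y$ to $g_mx$. By \eqref{eq:cal2} its $F_2$-length is at least
\[
q(h'^{-1}g_mh)\,\tau_2(a)-2\kappa\diam M .
\]
Moreover, $p+q(h'^{-1}g_mh)$ differs from $q(h^{-1}g_mh)=q(g_m)$ by at most a constant. So Lemma~\ref{lem:est}(b) applies with a constant $C'$. Let $\Theta,T$ be given by Proposition~\ref{prop:trap} for $K$ and $2C'+1$, and assume that $2\eta\kappa T\le1$. Then, for large $m$, all paths of the deformation are $(2C'+1,T)$-tight.

By Proposition~\ref{prop:trap}, the segment of $A_2$ from $o_2$ to $a^mo_2$ lies in $N_{r_*}(A)\cap N_\Theta(\ell_m)$. Its diameter tends to infinity with $m$. The $F_2$-axes form finitely many $G$-orbits, because $F_2$ is exceptional. So Lemma~\ref{lem:overlap} shows that $g_m$ commutes with a non-trivial power of $a$ for large $m$. Then $g_m\in\langle a\rangle$, which contradicts the choice of $g$. This settles case (Q).

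\subsection{Openness and density}
Let $U$ be a non-empty $C^r$-open subset of one of the spaces of metrics in Theorem~\ref{thm:main}. If $U$ contains an exceptional metric $F$, then it contains $e^\psi F$ for a sufficiently small $\psi$ with zero set $c(S^1)$. That metric has a $C^0$-neighbourhood without exceptional metrics. So in any case $U$ has a non-empty open subset without exceptional metrics. This completes the proof of Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
If $G=1$, use \cite{Ra94}. If $M$ has no exceptional metric, there is nothing to prove. So assume that $G\ne1$ and that an exceptional metric exists. By Lemma~\ref{lem:classes}, $G$ is covered by the conjugates of finitely many cyclic subgroups.

If some $g\ne1$ has stable length zero, then its powers lie in finitely many conjugacy classes by the same lemma, and \cite[Theorem~A]{BTZ} applies. Otherwise every $g\ne1$ is undistorted. Then $G$ has infinitely many conjugacy classes, and every $g\neq 1$ has infinite cyclic centralizer by Proposition~\ref{prop:axes}. Theorem~\ref{thm:main} now applies, unless $M$ is aspherical and every homogeneous quasimorphism on $G$ vanishes.
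\end{proof}

\section{Proof of Theorem \ref{thm:sum}}

We use coefficients in the given field. Suppose that a Finsler metric has only finitely many distinct contractible closed geodesics. Fix $r\ge2$ with $k:=r(j-1)\ge2n$. Let $\Lambda X$ be the space of $H^1$ loops in $X$. It covers the space of contractible loops in $M$. Let $\Lambda^TX$ be the set of loops of energy at most $T^2$.

The first step is the index argument of Gromoll and Meyer \cite{GM}. For a closed geodesic $c$, either $\ind c^m=0$ for all $m$, or $\ind c^m\to\infty$. The kernel of the Hessian always has dimension at most $2n-1$. For these facts see \cite{Bo}, and \cite{Ra92} for the Finsler case. So there is $T$ such that no contractible closed geodesic of length at least $T$ satisfies $\ind\le k\le\ind+\dim\ker$.

Pass to the finite-dimensional approximation by broken geodesics \cite{Ra92}, and perturb the energy near its non-constant critical points to make them non-degenerate. This shows that, up to homotopy, each higher regular sublevel set of contractible loops in $M$ is obtained from the sublevel set at $T^2$ by attaching cells of dimensions other than $k$. The same then holds in the covering space. Hence
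\begin{equation}\label{eq:onto}
H_k(\Lambda^TX)\to H_k(\Lambda X)\quad\text{is surjective.}
\end{equation}

By assumption there are a compact set $Z\subset X$, a class $\alpha\in H^j(X,X\setminus Z)$ and a map $f\colon S^j\to Z$ with $\alpha(f)=1$. Since $G$ is infinite, we can choose translates $(Z_i,\alpha_i,f_i)$, $1\le i\le r$, so far apart that no loop in $\Lambda^TX$ meets two of the sets $Z_i$. Then $\alpha_i(f_l)=\delta_{il}$.

Pull $\alpha_i$ back by the evaluation map $S^1\times\Lambda X\to X$ and integrate over $S^1$. This gives a class
\[
\theta_i\in H^{j-1}\bigl(\Lambda X,\Lambda(X\setminus Z_i)\bigr).
\]
The open sets $\Lambda(X\setminus Z_1)$ and $\Lambda(X\setminus Z_2)$ cover $\Lambda^TX$. So the product $\theta_1\cdots\theta_r\in H^k(\Lambda X)$ vanishes on $\Lambda^TX$. By \eqref{eq:onto} it is zero.

On the other hand, homotope the maps $f_i$ to a common base point, and view each of them as an $S^{j-1}$-family of based loops. Concatenation gives a map $(S^{j-1})^r\to\Lambda X$. Since $\alpha_i(f_l)=\delta_{il}$, this map pulls $\theta_i$ back to a generator coming from the $i$-th factor. So $\theta_1\cdots\theta_r\ne0$, a contradiction.

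Finally let $M=M_1\#M_2$ be as in the theorem. The least $j>0$ with $H_j(M_2;\Z)\ne0$ satisfies $2\le j<n$. By the Hurewicz theorem, some class in $H^j(M_2)$, with suitable field coefficients, is non-zero on a $j$-sphere in $M_2$ minus a ball. This punctured manifold lifts to $X$. Collapsing the complement of one lift to a point gives a map $X\to M_2$, and the class pulls back to the required element of $H^j_c(X)$. \qed

\end{document}
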